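\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Ndb}{\mathbb{N}}
\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\Rdb}{\mathbb{R}}
\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Pdb}{\mathbb{P}}
\newcommand{\Edb}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\bignorm}[1]{\bigl\Vert#1\bigr\Vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{The $\Lambda(p)$ problem for matrix units in Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A set $A\subset\Ndb^2$ is a $\sigma(p)$-set if the matrix units indexed by $A$ form an unconditional basic sequence in the Schatten class $S^p$. For $p>2$, such a set has $O(n^{1+2/p})$ elements in $\{1,\ldots,n\}^2$, and Harcharras showed that this order is attained when $p$ is an even integer. We prove that it is attained for every $2<p<\infty$. In particular there is a $\sigma(p)$-set which is a $\sigma(q)$-set for no $q>p$. This is the matrix counterpart of Bourgain's solution of the $\Lambda(p)$ problem. More precisely, we find the order of the $\sigma(p)$-constant of a random set of any density $\delta$. We also show that an $n\times n$ matrix prescribed on such a set, with rows and columns of norm at most $1$, has a completion of operator norm at most $C(\log n/\log(1/\delta))^{1/2}$. For $\delta\leq 1/2$, no set of the same density does better, up to a constant factor.
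\end{abstract}

\maketitle

\noindent{\it Mathematics Subject Classification: Primary 47B10; Secondary 43A46, 46B09, 46L52}

\medskip\section{Introduction}

We are concerned with the sets of matrix entries on which the noncommutative Khintchine inequalities remain valid when the random signs are removed. We write $[n]=\{1,\ldots,n\}$, we let $M_n$ be the space of complex $n\times n$ matrices, and we let $E_{ij}$ be the matrix units. For $1\leq p\leq\infty$, the norm $\norm{x}_p$ of the Schatten class $S^p$ is the $\ell^p$-norm of the nonincreasing sequence $\mu(x)=(\mu_i(x))_i$ of the singular values of $x$. Given $A\subset\Ndb^2$, we let $M_A$ be the linear span of $\{E_{ij}:(i,j)\in A\}$. We let $P_A$ be the Schur multiplier which keeps the entries in $A$ and replaces the other ones by $0$.

For a finitely supported matrix $x=[x_{ij}]$, consider the sequences $r(x)$ and $c(x)$ given by
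$$
r_i(x)=\Bigl(\sum_j|x_{ij}|^2\Bigr)^{\frac12}\qquad\hbox{and}\qquad
c_j(x)=\Bigl(\sum_i|x_{ij}|^2\Bigr)^{\frac12}.
$$
We put $\norm{x}_{p,r}=\norm{r(x)}_{\ell^p}$ and $\norm{x}_{p,c}=\norm{c(x)}_{\ell^p}$, and then
$$
\norm{x}_{p,\max}=\max\bigl\{\norm{x}_{p,r},\norm{x}_{p,c}\bigr\},\qquad
\norm{x}_{p,\inf}=\inf_{x=x'+x''}\bigl\{\norm{x'}_{p,r}+\norm{x''}_{p,c}\bigr\}.
$$
All these norms are nondecreasing functions of the moduli $|x_{ij}|$. By convexity and duality,
\begin{equation}\label{1Easy}
\norm{x}_{p,\max}\leq\norm{x}_p\quad(p\geq2),\qquad\qquad
\norm{x}_p\leq\norm{x}_{p,\inf}\quad(p\leq2).
\end{equation}

The notation $U\lesssim V$ will mean that $U\leq CV$ for a constant $C$ depending at most on the exponents under consideration, and $U\approx V$ will mean that $U\lesssim V\lesssim U$. Let $(\varepsilon_{ij})$ be independent random signs. Applied to the family $(x_{ij}E_{ij})$, the inequalities of Lust-Piquard and Pisier \cite{LP,LPP} give
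\begin{equation}\label{1Khintchine}
\Edb\bignorm{[\varepsilon_{ij}x_{ij}]}_p\,\approx\,
\begin{cases}\norm{x}_{p,\max}&\hbox{if }2\leq p<\infty,\\
\norm{x}_{p,\inf}&\hbox{if }1\leq p\leq2.\end{cases}
\end{equation}
Let $\sigma_p(A)$ be the least constant $K\in[0,\infty]$ such that every $x\in M_A$ satisfies
$$
\norm{x}_p\leq K\norm{x}_{p,\max}\quad(\hbox{if }2\leq p<\infty),\qquad
\norm{x}_{p,\inf}\leq K\norm{x}_p\quad(\hbox{if }1\leq p<2).
$$
One calls $A$ a $\sigma(p)$-set when $\sigma_p(A)<\infty$. By (\ref{1Easy}) and (\ref{1Khintchine}), this happens exactly when $(E_{ij})_{(i,j)\in A}$ is an unconditional basic sequence in $S^p$. These sets were introduced by Harcharras \cite{H} for $p>2$ and studied further in \cite{HNO}. See \cite{P1} for the case $p<2$.

They are the matrix version of the $\Lambda(p)$-sets of integers. For $p>2$, Rudin \cite{R} showed that a $\Lambda(p)$-set has $O(n^{2/p})$ elements in $[n]$. For even $p$ he built examples of that order, which therefore are $\Lambda(q)$-sets for no $q>p$. The case of the other exponents, known as the $\Lambda(p)$ problem, was settled by Bourgain \cite{B}, and another proof was given by Talagrand \cite{T}.

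For matrices, the known results correspond to those of Rudin. A $\sigma(p)$-set with $p>2$ has $O(n^{1+2/p})$ elements in $[n]^2$, and for even $p$ there are $\sigma(p)$-sets of that order \cite{H,HNO}. The constructions rest on the expansion of ${\rm tr}((x^*x)^{p/2})$. As far as we know, it has remained open whether this order is attained for any other $p$, and whether there is then a $\sigma(p)$-set which is a $\sigma(q)$-set for no $q>p$. Indeed we are not aware of any earlier $\sigma(p)$-set, with $p\neq2$, of order larger than $n^{3/2}$. The selection theorems of \cite{B,T} compare a given norm with a Hilbertian one, so they do not apply directly to $\norm{\ }_{p,\max}$.

Both questions are answered by the next theorem.

\begin{theorem}\label{1Main}
Let $n\geq2$ and $\frac1n\leq\delta<1$. Let $A$ be the random subset of $[n]^2$ obtained by selecting each element independently with probability $\delta$. With probability at least $1-n^{-2}$, the following properties hold.
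\begin{itemize}
\item[(1)] For every $2<p<\infty$,
$$
\sigma_p(A)\,\leq\,C_p\,\max\bigl\{1,\ \delta\,n^{1-\frac2p}\bigr\}^{\frac12},
$$
where $C_p$ depends only on $p$.
\item[(2)] For an absolute constant $C$,
$$
\sigma_1(A)\,\leq\,C\,\Bigl(\frac{\log n}{\log(1/\delta)}\Bigr)^{\frac12}.
$$
\end{itemize}
\end{theorem}

\bigskip
The proof occupies Section 3, and its tools are gathered in Section 2. In Section 4 we check that neither estimate can be improved by any set of density $\delta\leq\frac12$. The choice $\delta=n^{2/p-1}$ then yields, for every $2<p<\infty$, a $\sigma(p)$-set of order $n^{1+2/p}$ which is a $\sigma(q)$-set for no $q>p$ (Corollary \ref{4Exact}). We also derive statements on idempotent Schur multipliers and on matrix completion. In Section 5 we replace $S^p$ by more general symmetric spaces.

The plan of the proof is borrowed from the noncommutative Paley inequality of Le Merdy and Sukochev \cite[Sect. 3]{LMS}, which develops an argument of \cite{LPP}. There, an element is written as a product $gh$ in the $2$-convexification of the space, and its coefficients are split in two according to which factor dominates. One part is estimated by a row norm and the other one by a column norm, and the upper Khintchine estimate follows by duality. We proceed in the same way, comparing the $i$-th row of $g$ with the $j$-th column of $h$. The Littlewood--Paley estimate used in \cite{LMS} is replaced by Proposition \ref{3Block}, which we prove with Riesz products in the functions $\varepsilon_i\otimes\varepsilon_j$.

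Our matrices have scalar entries. We do not know whether Theorem \ref{1Main} extends to operator entries, and we leave open the related problem on the completely bounded $\Lambda(p)$-sets of \cite{H}.

\medskip\section{Preliminaries and background}

We fix an integer $n\geq2$. The conjugate exponent of $p$ is denoted by $p'$, and we use the pairing $\langle x,y\rangle=\sum_{i,j}x_{ij}y_{ij}$ on $M_n$. For this pairing, $\norm{\ }_{p}$ is dual to $\norm{\ }_{p'}$ and $\norm{\ }_{p,\max}$ is dual to $\norm{\ }_{p',\inf}$. This gives a concrete meaning to $\sigma_1(A)$.

\begin{lemma}\label{2Completion}
Let $A\subset[n]^2$. Then $\sigma_1(A)$ is the least constant $K$ such that for every $x\in M_A$, there is $b\in M_n$ with $P_Ab=x$ and $\norm{b}_\infty\leq K\norm{x}_{\infty,\max}$.
\end{lemma}

\begin{proof}
On $M_A$, the dual norm of $\norm{\ }_1$ is $x\mapsto\min\{\norm{b}_\infty:P_Ab=x\}$, by the Hahn--Banach theorem. The dual norm of $\norm{\ }_{1,\inf}$ is $\norm{\ }_{\infty,\max}$, because $P_A$ is a contraction for these two norms. The result follows.
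\end{proof}

Factorization is elementary in our setting. If $y=u|y|$ is a polar decomposition of $y\in M_n$, with $u$ unitary, then $g=u|y|^{1/2}$ and $h=|y|^{1/2}$ satisfy
\begin{equation}\label{2Factor}
y=gh,\qquad \norm{g}_2^2=\norm{h}_2^2=\norm{y}_1,\qquad
\norm{g}_\infty^2=\norm{h}_\infty^2=\norm{y}_\infty.
\end{equation}

Interpolation will enter through the following form of Marcinkiewicz's argument.

\begin{lemma}\label{2Sum}
Let $0<t<s<\infty$. For any finitely supported family $(\xi_k)_{k\in\Zdb}$ in $[0,1]$,
$$
\Bigl(\sum_k2^k\xi_k\Bigr)^s\,\lesssim\,\sum_k2^{ks}\xi_k^{\,t}.
$$
\end{lemma}

\begin{proof}
Call $B^s$ the right-hand side. Then $\xi_k\leq\min\{1,(B2^{-k})^{s/t}\}$. Use the first bound when $2^k\leq B$ and the second one when $2^k>B$. Since $s/t>1$, both geometric sums are $\lesssim B$.
\end{proof}

\bigskip
Let $I,J$ be nonempty subsets of $[n]$ and let $\Omega_{I,J}=\{-1,1\}^I\times\{-1,1\}^J$. For $e=(i,j)\in I\times J$, we let $\chi_e=\varepsilon_i\otimes\varepsilon_j$ be the function $(\omega,\omega')\mapsto\omega_i\omega'_j$ on $\Omega_{I,J}$. For a probability measure $\nu$ on $\Omega_{I,J}$, we put
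$$
\widehat\nu(e)=\int\chi_e\,d\nu\ \in[-1,1],\qquad e\in I\times J.
$$
We use Grothendieck's theorem in its dual form, with the fact that the real Grothendieck constant is less than $2$ (see e.g. \cite{P2}).

\begin{proposition}\label{2GT}
Let $(u_i)_{i\in I}$ and $(v_j)_{j\in J}$ belong to the unit ball of a real Hilbert space. There is a probability measure $\nu$ on $\Omega_{I,J}$ such that $u_i\cdot v_j=2\,\widehat\nu(i,j)$ for all $(i,j)\in I\times J$.
\end{proposition}

We shall describe the size of $\widehat\nu$ by means of a small collection of subsets of $[n]^2$. Consider the following data:
\begin{itemize}
\item[--] two nonempty sets $I,J\subset[n]$ and two integers $k\geq1$, $N\geq0$;
\item[--] elements $e_1,\ldots,e_N$ of $I\times J$, not necessarily distinct;
\item[--] numbers $\theta_1,\ldots,\theta_N\in\{\pm2^{-1},\ldots,\pm2^{-k}\}$ with $|\theta_1|\geq\cdots\geq|\theta_N|$.
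\end{itemize}
Their length is by definition $|I|+|J|+k+N$. Let $\pi$ be the probability measure on $\Omega_{I,J}$ proportional to the Riesz product $\prod_{l=1}^N(1+\theta_l\chi_{e_l})$, and associate to the data the set
\begin{equation}\label{2Level}
L=\bigl\{e\in I\times J\,:\,|\widehat\pi(e)|>4\cdot2^{-k}\bigr\}.
\end{equation}
For $\ell\geq3$, we let $\LL_\ell$ be the collection of all sets associated to data of length $\ell$. Then
\begin{equation}\label{2Count}
|\LL_\ell|\leq n^{5\ell}.
\end{equation}
Indeed, there are at most $\binom{\ell}{3}\leq n^\ell$ choices for the quadruple $(|I|,|J|,k,N)$. Once it is fixed, there are at most $n^{|I|+|J|}$ choices for $(I,J)$, $n^{2N}$ for the $e_l$, $2^N$ for the signs of the $\theta_l$, and $\binom{N+k-1}{N}\leq2^{N+k}$ for their moduli. The product of these four numbers is at most $n^{4\ell}$.

\begin{lemma}\label{2Riesz}
Let $\nu$ be a probability measure on $\Omega_{I,J}$. There are integers $\ell_k\geq3$ and subsets $L_k\in\LL_{\ell_k}$ of $I\times J$, for $k\geq1$, such that
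\begin{equation}\label{2Budget}
\sum_{k\geq1}4^{-k}\ell_k\,\leq\,2\,(|I|+|J|)
\end{equation}
and
\begin{equation}\label{2Square}
\frac1{144}\,\widehat\nu(e)^2\,\leq\,\sum_{k\geq1}4^{-k}\,1_{L_k}(e)\,\leq\,\frac13\,\widehat\nu(e)^2,\qquad e\in I\times J.
\end{equation}
\end{lemma}

\begin{proof}
For a probability measure $\pi$ with full support in $\Omega_{I,J}$, consider the relative entropy
$$
H(\pi)=\int\log\frac{d\nu}{d\pi}\,d\nu\,\geq\,0.
$$
Let $k\geq1$ and suppose that $|\widehat\nu(e)-\widehat\pi(e)|>2\cdot2^{-k}$ for some $e\in I\times J$. Let $\theta=\pm2^{-k}$ have the sign of $\widehat\nu(e)-\widehat\pi(e)$, and replace $\pi$ by the probability measure
$$
\pi'=\frac{1+\theta\chi_e}{1+\theta\,\widehat\pi(e)}\,\pi.
$$
We call this a step of order $k$. Since $u-u^2\leq\log(1+u)\leq u$ for $|u|\leq\frac12$, we have
\begin{align*}
H(\pi)-H(\pi')&=\int\log(1+\theta\chi_e)\,d\nu-\log\bigl(1+\theta\,\widehat\pi(e)\bigr)\\
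&\geq\theta\bigl(\widehat\nu(e)-\widehat\pi(e)\bigr)-\theta^2\,\geq\,4^{-k}.
\end{align*}

Start from the uniform measure $\pi_0$, for which $H(\pi_0)\leq(|I|+|J|)\log2$. Given $\pi_{k-1}$, perform steps of order $k$ as long as possible. This stops after a finite number $N_k$ of steps, at a measure $\pi_k$ which satisfies
\begin{equation}\label{2Approx}
|\widehat\nu(e)-\widehat\pi_k(e)|\leq2\cdot2^{-k},\qquad e\in I\times J.
\end{equation}
Adding up the decrements of $H$ over all orders, we get
$$
\sum_{k\geq1}4^{-k}N_k\leq(|I|+|J|)\log2.
$$

Define $L_k$ by (\ref{2Level}) with $\pi=\pi_k$. By construction $L_k\in\LL_{\ell_k}$, where $\ell_k=|I|+|J|+k+N_1+\cdots+N_k$. We have
$$
\sum_{k\geq1}4^{-k}\ell_k=\frac{|I|+|J|}{3}+\frac49+\frac43\sum_{k\geq1}4^{-k}N_k,
$$
and (\ref{2Budget}) follows since $|I|+|J|\geq2$. Next, (\ref{2Approx}) implies that
$$
\bigl\{|\widehat\nu|>6\cdot2^{-k}\bigr\}\,\subset\,L_k\,\subset\,\bigl\{|\widehat\nu|>2\cdot2^{-k}\bigr\}.
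$$
The second inclusion gives the upper bound in (\ref{2Square}) by summing a geometric series. For the lower bound, assume that $\widehat\nu(e)\neq0$ and let $k$ be the least integer such that $6\cdot2^{-k}<|\widehat\nu(e)|$. Then $k\geq1$, $e\in L_k$ and $2^{-k}\geq|\widehat\nu(e)|/12$.
\end{proof}

\begin{remark}\label{2Credit}
For a fixed $k$, the above iteration and its analysis by entropy are the multiplicative weights method, in the form used by Hardt and Rothblum \cite{HRo} (see also \cite{AHK}). The idea of estimating a random sum of squares through the level sets of approximations of low complexity appears in the work of Haviv and Regev \cite{HRe}. What matters here is that all the orders $k$ share the same supply of entropy, so that the number of scales does not appear in (\ref{2Budget}). Uniform convexity plays a similar role in \cite{T}.
\end{remark}

\medskip\section{Proof of the main result}

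In this section $n\geq2$ and $\frac1n\leq\delta<1$ are fixed. We first isolate the only property of random sets that we need. We say that $A\subset[n]^2$ is $\delta$-scattered if
\begin{equation}\label{3Scattered}
\lambda^{|A\cap L|}\,\leq\,n^{6\ell}\,(1-\delta+\delta\lambda)^{|L|}
\end{equation}
for all $\ell\geq3$, $L\in\LL_\ell$ and $\lambda\geq1$.

\begin{lemma}\label{3Random}
The random set of Theorem \ref{1Main} is $\delta$-scattered with probability at least $1-n^{-2}$.
\end{lemma}

\begin{proof}
Fix $\ell$ and $L\in\LL_\ell$, and let $X=|A\cap L|$. Let $m$ be the largest integer such that $\Pdb(X\geq m)>n^{-6\ell}$. By Markov's inequality,
$$
n^{-6\ell}\lambda^m\leq\Edb\,\lambda^X=(1-\delta+\delta\lambda)^{|L|},\qquad\lambda\geq1.
$$
So (\ref{3Scattered}) holds for all $\lambda\geq1$ as soon as $X\leq m$, and $\Pdb(X>m)\leq n^{-6\ell}$. By (\ref{2Count}), the total probability of failure is at most $\sum_{\ell\geq3}n^{-\ell}\leq n^{-2}$.
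\end{proof}

Let $A$ be $\delta$-scattered and let $L\in\LL_\ell$. Taking logarithms in (\ref{3Scattered}), we find that
\begin{equation}\label{3Count1}
|A\cap L|\,\leq\,\delta\lambda|L|+6\ell\,\frac{\log n}{\log\lambda},\qquad\lambda\geq3.
\end{equation}
If $L\subset A$, we may divide (\ref{3Scattered}) by $\lambda^{|L|}$ and let $\lambda\to\infty$. This shows that
\begin{equation}\label{3Count2}
|L|\,\leq\,6\ell\,\frac{\log n}{\log(1/\delta)}\qquad\hbox{whenever }L\subset A.
\end{equation}
As in \cite{B,T}, the denominators will serve to cancel the factor $\log n$.

\begin{proposition}\label{3Block}
Let $A\subset[n]^2$ be $\delta$-scattered. Let $g,h\in M_n$, let $I,J\subset[n]$, and let $a,b>0$ be such that $r_i(g)^2\leq a$ for $i\in I$ and $c_j(h)^2\leq b$ for $j\in J$. Put $y=P_{I\times J}(gh)$. The following estimates hold with absolute constants.
\begin{itemize}
\item[(1)] For every $\lambda\geq3$,
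$$
\norm{P_Ay}_2^2\,\lesssim\,\delta\lambda\,\norm{y}_2^2+\frac{\log n}{\log\lambda}\,ab\,(|I|+|J|).
$$
\item[(2)] If $y\in M_A$, then
$$
\norm{y}_2^2\,\lesssim\,\frac{\log n}{\log(1/\delta)}\,ab\,(|I|+|J|).
$$
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $I$ and $J$ are nonempty and, by homogeneity, that $a=b=1$. On $I\times J$, each of the real matrices $[{\rm Re}\,y_{ij}]$ and $[{\rm Im}\,y_{ij}]$ is of the form $[u_i\cdot v_j]$, with $u_i,v_j$ in the unit ball of $\Rdb^{2n}$. Both vanish outside $A$ if $y\in M_A$. By Proposition \ref{2GT}, it therefore suffices to prove the estimates when $y$ is equal to $\widehat\nu$ on $I\times J$, for a probability measure $\nu$ on $\Omega_{I,J}$, and to $0$ elsewhere.

Let $L_k$ and $\ell_k$ be given by Lemma \ref{2Riesz}. By (\ref{2Square}), (\ref{3Count1}) and (\ref{2Budget}),
\begin{align*}
\norm{P_Ay}_2^2&\leq144\sum_k4^{-k}|A\cap L_k|\\
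&\leq144\,\delta\lambda\sum_k4^{-k}|L_k|+864\,\frac{\log n}{\log\lambda}\sum_k4^{-k}\ell_k\\
&\leq48\,\delta\lambda\,\norm{y}_2^2+1728\,\frac{\log n}{\log\lambda}\,(|I|+|J|).
\end{align*}
This is (1). If $y\in M_A$, the upper bound in (\ref{2Square}) shows that each $L_k$ is contained in $A$. We can then use (\ref{3Count2}) in place of (\ref{3Count1}), and we obtain (2).
\end{proof}

We now fix $2<p<\infty$ and we put
$$
\alpha=1-\frac2p=\frac2{p'}-1\qquad\hbox{and}\qquad D=\max\{1,\delta n^\alpha\}^{\frac12}.
$$
Since $0<\alpha<1$, we can choose $\beta$ and $t$, depending only on $p$, such that
\begin{equation}\label{3Exponents}
\alpha\,<\,\frac2t-1\,<\,\beta\,<\,\min\Bigl\{1,\frac{3\alpha}2\Bigr\}.
\end{equation}
Note that $1<t<p'<2$. The next lemma is the factorization step.

\begin{lemma}\label{3Restricted}
Let $A\subset[n]^2$ be $\delta$-scattered, and let $y\in M_n$ have rank $m$ and satisfy $\norm{y}_\infty\leq1$. There is a decomposition $P_Ay=z+w'+w''$ such that $\norm{w'}_{\infty,r}\leq1$, $\norm{w''}_{\infty,c}\leq1$, and
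$$
\norm{z}_2^2\lesssim\delta m,\qquad
\norm{w'}_{t,r}^t\lesssim D^tm,\qquad
\norm{w''}_{t,c}^t\lesssim D^tm.
$$
\end{lemma}

\begin{proof}
Write $y=gh$ as in (\ref{2Factor}). Then $g$ and $h$ are contractions and $\norm{g}_2^2=\norm{h}_2^2\leq m$. For $k,l\geq0$, let
$$
I_k=\bigl\{i:2^{-k-1}<r_i(g)^2\leq2^{-k}\bigr\},\qquad
J_l=\bigl\{j:2^{-l-1}<c_j(h)^2\leq2^{-l}\bigr\}.
$$
The matrix $y$ vanishes outside the union of the disjoint rectangles $I_k\times J_l$, and
\begin{equation}\label{3Sizes}
\sum_k2^{-k}|I_k|\leq2m,\qquad\sum_l2^{-l}|J_l|\leq2m.
\end{equation}
We split $y$ according to the dominant factor. Namely $y=\sum_ky'_k+\sum_ly''_l$, with
$$
y'_k=\sum_{l\geq k}P_{I_k\times J_l}\,y\qquad\hbox{and}\qquad
y''_l=\sum_{k>l}P_{I_k\times J_l}\,y.
$$

Let $k\geq0$. By (\ref{3Sizes}), we have $\sum_{l\geq k}2^{-k-l}(|I_k|+|J_l|)\leq6m2^{-k}$. Applying Proposition \ref{3Block} (1) to each rectangle and summing over $l\geq k$, we obtain
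\begin{equation}\label{3Level}
\norm{P_Ay'_k}_2^2\,\lesssim\,\delta\lambda\,\norm{y'_k}_2^2+\frac{\log n}{\log\lambda}\,m2^{-k},\qquad\lambda\geq3.
\end{equation}
If $2^k\leq\sqrt n$, we take $\lambda=3n^{\alpha/4}$. Then $\log n/\log\lambda\leq4/\alpha$ and
$$
\delta\lambda\,\leq\,3D^2n^{-3\alpha/4}\,\leq\,3D^22^{-3\alpha k/2}.
$$
Since $\norm{y'_k}_2^2\leq\norm{y}_2^2\leq m$, the right-hand side of (\ref{3Level}) is $\lesssim D^2m2^{-\beta k}$. If $2^k>\sqrt n$, we take $\lambda=3$. Then $\log n\leq2k$, and the last term of (\ref{3Level}) is $\lesssim m2^{-\beta k}$ because $\beta<1$. In both cases,
\begin{equation}\label{3Alternative}
\norm{P_Ay'_k}_2^2\,\lesssim\,\max\bigl\{\delta\norm{y'_k}_2^2,\ D^2m2^{-\beta k}\bigr\}.
\end{equation}

Let $F$ be the set of all $k$ such that $\delta\norm{y'_k}_2^2\geq D^2m2^{-\beta k}$, and put
$$
z'=\sum_{k\in F}P_Ay'_k\qquad\hbox{and}\qquad w'=\sum_{k\notin F}P_Ay'_k.
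$$
The $y'_k$ are restrictions of $y$ to disjoint sets, so $\norm{z'}_2^2\lesssim\delta\norm{y}_2^2\leq\delta m$, and $r_i(w')\leq r_i(y)\leq1$ for every $i$. The nonzero rows of $y'_k$ are indexed by elements of $I_k$. Hence by H\"older's inequality, (\ref{3Sizes}) and (\ref{3Alternative}),
$$
\sum_ir_i(w')^t\,\leq\,\sum_{k\notin F}|I_k|^{1-\frac t2}\,\norm{P_Ay'_k}_2^t
\,\lesssim\,D^tm\sum_{k\geq0}2^{k(1-\frac t2-\frac{\beta t}2)}.
$$
The last series converges by (\ref{3Exponents}).

Exchanging rows and columns, we write in the same way $\sum_lP_Ay''_l=z''+w''$, with the corresponding estimates. It remains to put $z=z'+z''$.
\end{proof}

We can now prove a Paley type inequality for scattered sets.

\begin{theorem}\label{3Paley}
Let $2<p<\infty$ and let $A\subset[n]^2$ be $\delta$-scattered. Then
$$
\norm{P_Ay}_{p',\inf}\,\lesssim\,D\,\norm{y}_{p'},\qquad y\in M_n.
$$
\end{theorem}

\begin{proof}
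Assume that $\norm{y}_{p'}=1$. For $k\leq0$, let $m_k$ be the number of singular values of $y$ in $(2^{k-1},2^k]$. Then
\begin{equation}\label{3Ranks}
\sum_{k\leq0}2^{kp'}m_k\leq2^{p'}\leq4.
\end{equation}
The singular value decomposition gives a finite sum $y=\sum_{k\leq0}2^ky_k$, where $y_k$ is a contraction of rank $m_k$. Let $P_Ay_k=z_k+w'_k+w''_k$ be given by Lemma \ref{3Restricted}. Then $P_Ay=z+w'+w''$, with $z=\sum_k2^kz_k$, $w'=\sum_k2^kw'_k$ and $w''=\sum_k2^kw''_k$.

By (\ref{3Ranks}) and since $p'<2$,
$$
\norm{z}_2\,\lesssim\,\delta^{\frac12}\sum_{k\leq0}2^km_k^{\frac12}
\,\leq\,2\,\delta^{\frac12}\sum_{k\leq0}2^{k(1-\frac{p'}2)}\,\lesssim\,\delta^{\frac12}.
$$
As $z$ has $n$ rows, H\"older's inequality gives $\norm{z}_{p',r}\leq n^{\alpha/2}\norm{z}_2\lesssim D$.

Next, for each $i$, we apply Lemma \ref{2Sum} with $s=p'$ and $\xi_k=r_i(w'_k)/D\in[0,1]$. Summing over $i$, we get
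$$
\norm{w'}_{p',r}^{p'}\,\leq\,\sum_i\Bigl(\sum_k2^kr_i(w'_k)\Bigr)^{p'}
\lesssim\,D^{p'-t}\sum_k2^{kp'}\norm{w'_k}_{t,r}^t
\,\lesssim\,D^{p'}\sum_k2^{kp'}m_k.
$$
Thus $\norm{w'}_{p',r}\lesssim D$, and likewise $\norm{w''}_{p',c}\lesssim D$. The decomposition $P_Ay=(z+w')+w''$ yields the result.
\end{proof}

\begin{proof}[{\it Proof of Theorem \ref{1Main}.}]
By Lemma \ref{3Random}, it suffices to prove both estimates for a $\delta$-scattered set $A$.

Part (1) follows by duality. For $x\in M_A$ and $y\in M_n$, Theorem \ref{3Paley} gives
$$
|\langle x,y\rangle|=|\langle x,P_Ay\rangle|\leq\norm{x}_{p,\max}\norm{P_Ay}_{p',\inf}\lesssim D\,\norm{x}_{p,\max}\norm{y}_{p'}.
$$
Hence $\norm{x}_p\lesssim D\norm{x}_{p,\max}$.

To prove (2), let $y\in M_A$ and write $y=gh$ as in (\ref{2Factor}). Put $a_i=r_i(g)^2$ and $b_j=c_j(h)^2$, so that $\sum_ia_i=\sum_jb_j=\norm{y}_1$. Let $\widetilde g$ and $\widetilde h$ be obtained by normalizing the nonzero rows of $g$ and the nonzero columns of $h$, and let $\widetilde y=\widetilde g\,\widetilde h$. Then $y_{ij}=(a_ib_j)^{1/2}\widetilde y_{ij}$, and $\widetilde y_{ij}=0$ if $a_ib_j=0$. In particular $\widetilde y\in M_A$.

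For $u>0$, let $I_u=\{i:a_i>u\}$ and $J_u=\{j:b_j>u\}$. Put $\Gamma=\log n/\log(1/\delta)$. By Proposition \ref{3Block} (2),
\begin{align*}
\sum_{i,j}\min\{a_i,b_j\}\,|\widetilde y_{ij}|^2
&=\int_0^\infty\norm{P_{I_u\times J_u}\widetilde y}_2^2\,du\\
&\lesssim\,\Gamma\int_0^\infty\bigl(|I_u|+|J_u|\bigr)\,du\,=\,2\,\Gamma\,\norm{y}_1.
\end{align*}
Let $y'$ be the restriction of $y$ to $\{(i,j):a_i\geq b_j\}$, and let $y''=y-y'$. Then $|y'_{ij}|^2\leq a_i\min\{a_i,b_j\}|\widetilde y_{ij}|^2$. By the Cauchy--Schwarz inequality,
$$
\norm{y'}_{1,r}\,\leq\,\Bigl(\sum_ia_i\Bigr)^{\frac12}\Bigl(\sum_{i,j}\min\{a_i,b_j\}\,|\widetilde y_{ij}|^2\Bigr)^{\frac12}\lesssim\,\Gamma^{\frac12}\norm{y}_1.
$$
The same bound holds for $\norm{y''}_{1,c}$. Hence $\norm{y}_{1,\inf}\lesssim\Gamma^{1/2}\norm{y}_1$, with an absolute constant.
\end{proof}

\medskip\section{Optimality and examples}

We first show that the estimates of Theorem \ref{1Main} are best possible among all sets of a given density $\delta\leq\frac12$. Up to the value of the constant, part (1) below is the density bound of \cite{H,HNO}. We include a short proof.

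\begin{proposition}\label{4Optimal}
Let $n\geq2$, let $A\subset[n]^2$ be nonempty, and let $\delta=|A|/n^2$.
\begin{itemize}
\item[(1)] For $2<p<\infty$, we have $\sigma_p(A)^2\geq\max\bigl\{1,\frac12\delta n^{1-2/p}\bigr\}$.
\item[(2)] We have $\displaystyle\sigma_1(A)^2\geq\frac{\log n}{2\log(3/\delta)}$.
\end{itemize}
\end{proposition}

\begin{proof}
A single matrix unit shows that $\sigma_p(A)\geq1$. Put $d=\delta n$. As long as some row or column contains a positive number of elements of the set which is less than $d/2$, delete these elements. Fewer than $dn=|A|$ elements are deleted in all. We end up with a nonempty set $B\subset A$ whose nonempty rows and columns have cardinalities $d_i\geq d/2$ and $d'_j\geq d/2$. Define $x\in M_B$ by $x_{ij}=(d_id'_j)^{-1/2}$ for $(i,j)\in B$. Testing $x$ on the vectors $(d_i^{1/2})_i$ and $((d'_j)^{1/2})_j$, which both have norm $|B|^{1/2}$, we see that $\norm{x}_p\geq\norm{x}_\infty\geq1$. On the other hand $r_i(x)^2\leq2/d$ and $c_j(x)^2\leq2/d$, so that $\norm{x}_{p,\max}^2\leq2n^{2/p}/d$. This proves (1).

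Let $k\geq2$ be the least integer such that $A$ contains no product $I\times J$ with $|I|=|J|=k$. We claim that $k\geq\log n/\log(3/\delta)$. This is clear if $k>\sqrt n$. Otherwise we use the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, which says that such a set satisfies $|A|\leq(k-1)^{1/k}n^{2-1/k}+kn$. It gives $\delta\leq3n^{-1/k}$, whence the claim. Now $A$ contains a product $I\times J$ with $|I|=|J|=k-1$. Its indicator $x$ satisfies $\norm{x}_{\infty,\max}=(k-1)^{1/2}$, and $\norm{b}_\infty\geq k-1$ whenever $P_Ab=x$. By Lemma \ref{2Completion}, $\sigma_1(A)^2\geq k-1\geq k/2$.
\end{proof}

We come to the matrix version of Bourgain's theorem. When $p$ is an even integer, exact $\sigma(p)$-sets and idempotent multipliers as in (3) below were obtained in \cite{H}. For general $2\leq p<q$, Caspers and Wildschut \cite{CW} found Schur multipliers which are bounded on $S^p$ and not on $S^q$.

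\begin{corollary}\label{4Exact}
For every $2<p<\infty$, there is a set $A\subset\Ndb^2$ with the following properties.
\begin{itemize}
\item[(1)] $A$ is a $\sigma(p)$-set and a $\sigma(1)$-set, and $|A\cap[n]^2|\approx n^{1+2/p}$ for $n\geq1$.
\item[(2)] $A$ is a $\sigma(q)$-set for no $p<q<\infty$.
\item[(3)] The idempotent Schur multiplier $P_A$ is bounded on $S^q$ if and only if $p'\leq q\leq p$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{1Main} with $\delta=n^{2/p-1}$, and put $d=\delta n=n^{2/p}$. By Chernoff's inequality, with probability at least $1-4ne^{-d/8}$, every row and every column of the random set has between $d/2$ and $2d$ elements. So for all large $n$, there is a set $A_n\subset[n]^2$ with this property such that $\sigma_p(A_n)\lesssim1$ and $\sigma_1(A_n)\lesssim1$. For the finitely many other values of $n$, put $A_n=[n]^2$. Let $A$ be the set obtained by placing a copy of $A_{2^k}$ in the square $\{2^k,\ldots,2^{k+1}-1\}^2$, for each $k\geq0$.

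Any $x\in M_A$ is block diagonal. Denoting its blocks by $x_k$, we have
$$
\norm{x}_p^p=\sum_k\norm{x_k}_p^p\,\lesssim\,\sum_k\bigl(\norm{x_k}_{p,r}^p+\norm{x_k}_{p,c}^p\bigr)\leq2\norm{x}_{p,\max}^p
$$
and
$$
\norm{x}_{1,\inf}\leq\sum_k\norm{x_k}_{1,\inf}\,\lesssim\,\sum_k\norm{x_k}_1=\norm{x}_1.
$$
The set $[n]^2$ contains one of the above squares with side at least $n/4$, so $|A\cap[n]^2|\gtrsim n^{1+2/p}$. The reverse estimate follows from Proposition \ref{4Optimal} (1). The same proposition gives $\sigma_q(A_n)\geq\frac12n^{1/p-1/q}$. This proves (1) and (2).

By (\ref{1Easy}), any finitely supported matrix $x$ satisfies
$$
\norm{P_Ax}_p\leq\sigma_p(A)\norm{P_Ax}_{p,\max}\leq\sigma_p(A)\norm{x}_{p,\max}\leq\sigma_p(A)\norm{x}_p.
$$
By duality and interpolation, $P_A$ is bounded on $S^q$ for $p'\leq q\leq p$. Now let $1\leq q<p'$, let $n$ be a large power of $2$, and let $x$ be the indicator of $A_n$. Then $\norm{x}_2\gtrsim n^{1/2}d^{1/2}$ and $\norm{x}_p\lesssim n^{1/p}d^{1/2}$. Define $\theta\in(0,1)$ by $\frac12=\frac\theta p+\frac{1-\theta}q$. From $\norm{x}_2\leq\norm{x}_p^\theta\norm{x}_q^{1-\theta}$ we get
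$$
\norm{x}_q\,\gtrsim\,n^{\frac1q}d^{\frac12}=n^{\frac1q+\frac1p}.
$$
But $x$ is the image under $P_{A_n}$ of the $n\times n$ matrix with all entries equal to $1$, whose norm in $S^q$ is $n$. Since $\frac1q+\frac1p>1$, $P_A$ is not bounded on $S^q$. The case $q>p$ follows by duality.
\end{proof}

\begin{remark}
The event considered in Theorem \ref{1Main} does not depend on the exponent. Thus the same construction with $\delta=n^{2/p-1}\log n$ gives a set which is a $\sigma(q)$-set for all $2<q<p$. By Proposition \ref{4Optimal}, it is not a $\sigma(p)$-set.
\end{remark}

In view of Lemma \ref{2Completion}, the second part of Theorem \ref{1Main} is a statement on the operator norm. We record two special cases.

\begin{corollary}\label{4Completion}
There is an absolute constant $C$ such that the following holds for $n\geq2$.
\begin{itemize}
\item[(1)] Let $0<\eta\leq1$ and let $A\subset[n]^2$ be a random set of density $n^{-\eta}$. With probability at least $1-n^{-2}$, every $x\in M_A$ whose rows and columns have norm at most $1$ agrees on $A$ with a matrix of operator norm at most $C\eta^{-1/2}$.
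\item[(2)] There is a partition $[n]^2=A\cup B$ such that $\sigma_1(A)$ and $\sigma_1(B)$ are at most $C(\log n)^{1/2}$. For any partition, one of these two constants is at least $C^{-1}(\log n)^{1/2}$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (1) is the case $\delta=n^{-\eta}$. For (2), apply Theorem \ref{1Main} with $\delta=\frac12$ to a random set and to its complement, which has the same distribution. The lower bound is Proposition \ref{4Optimal} (2), applied to the larger of the two sets.
\end{proof}

The ratio $\log n/\log(1/\delta)$ also occurs in an algebraic relative of Theorem \ref{1Main} (2). This is the determination in \cite{ABGMM} of the least rank of a matrix whose diagonal entries are nonzero and whose other entries are supported on a random graph.

\medskip\section{Symmetric spaces}

Let $E$ be a symmetric Banach sequence space. For $x\in M_n$, we put $\norm{x}_E=\norm{\mu(x)}_E$. We define $\norm{x}_{E,r}$, $\norm{x}_{E,c}$, $\norm{x}_{E,\max}$ and $\norm{x}_{E,\inf}$ as in Section 1, with $E$ in place of $\ell^p$. The main theorem of \cite{LMS} places Rademacher averages between the $\inf$ norm and the $\max$ norm. We show that on the sets constructed above, such estimates hold with no signs.

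We write $E\in{\rm Int}(\ell^1,\ell^p)$ when $E$ is an interpolation space for this couple. For $\tau>0$, let
$$
K(\tau,f)=\inf\bigl\{\norm{f_1}_{\ell^1}+\tau\norm{f_2}_{\ell^p}\,:\,f=f_1+f_2\bigr\}.
$$
By a theorem of Sparr \cite{S}, any $E\in{\rm Int}(\ell^1,\ell^p)$ is $K$-monotone. That is, there is a constant $C_E$ such that $\norm{f'}_E\leq C_E\norm{f}_E$ whenever $f\in E$ and $K(\tau,f')\leq K(\tau,f)$ for all $\tau>0$.

\begin{proposition}\label{5Symmetric}
Let $A\subset[n]^2$ be nonempty and let $x\in M_A$.
\begin{itemize}
\item[(1)] For any $E$, we have $\norm{x}_{E,\inf}\leq8\,\sigma_1(A)\,\norm{x}_E$.
\item[(2)] If $2<p<\infty$ and $E\in{\rm Int}(\ell^1,\ell^p)$, we have $\norm{x}_E\leq4\,C_E\,\sigma_p(A)\,\norm{x}_{E,\max}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E'$ denote the dual of the norm of $E$ on $\Cdb^n$. We claim that any $y\in M_A$ can be written as $y=P_Ab$, with $\norm{b}_{E'}\leq8\sigma_1(A)\norm{y}_{E',\max}$. Then
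$$
|\langle x,y\rangle|=|\langle x,b\rangle|\leq8\,\sigma_1(A)\,\norm{x}_E\norm{y}_{E',\max}.
$$
Since $\norm{\ }_{E,\inf}$ and $\norm{\ }_{E',\max}$ are dual norms on $M_A$, this gives (1).

To prove the claim, let $y'$ be the restriction of $y$ to $\{(i,j):r_i(y)\geq c_j(y)\}$. For $k\in\Zdb$, let $I_k=\{i:2^{k-1}<r_i(y)\leq2^k\}$. All the rows and columns of $y'_k=P_{I_k\times[n]}\,y'$ have norm at most $2^k$. By Lemma \ref{2Completion}, $y'_k=P_Ab_k$ with $\norm{b_k}_\infty\leq2^k\sigma_1(A)$. Multiplying $b_k$ on the left by a diagonal projection, we may assume that its rows outside $I_k$ vanish. Let $b'=\sum_kb_k$, so that $P_Ab'=y'$.

Let $(r_i^*)_i$ be the nonincreasing rearrangement of $r(y)$. If $2^{l-1}<r_i^*\leq2^l$, then $\sum_{k>l}b_k$ has rank less than $i$. Therefore
$$
\mu_i(b')\,\leq\,\sum_{k\leq l}\norm{b_k}_\infty\,\leq\,4\,\sigma_1(A)\,r_i^*.
$$
If $r_i^*=0$, then $b'$ has rank less than $i$ and $\mu_i(b')=0$. Hence $\norm{b'}_{E'}\leq4\sigma_1(A)\norm{y}_{E',r}$. We treat $y-y'$ in the same way, with columns instead of rows, and the claim follows.

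For (2), let $f=r(x)+c(x)$ and let $\tau>0$. Choose a decomposition $f=f_1+f_2$ which attains $K(\tau,f)$. Let $I=\{i\in[n]:|f_1(i)|\geq|f_2(i)|\}$ and $J=[n]\setminus I$, so that
$$
\norm{f1_I}_{\ell^1}+\tau\norm{f1_J}_{\ell^p}\leq2K(\tau,f).
$$
Put $x_2=P_{J\times J}\,x$ and $x_1=x-x_2=P_{I\times[n]}\,x+P_{J\times I}\,x$. By (\ref{1Easy}) and the definition of $\sigma_p(A)$,
$$
\norm{x_1}_1\leq\norm{f1_I}_{\ell^1}\qquad\hbox{and}\qquad\norm{x_2}_p\leq\sigma_p(A)\norm{f1_J}_{\ell^p}.
$$
For suitable unitaries $u$ and $v$, the sequence $\mu(x)$ is the diagonal of $ux_1v+ux_2v$. Taking the diagonal is a contraction from $S^q$ into $\ell^q$ for every $q\geq1$, and $\sigma_p(A)\geq1$. Thus $K(\tau,\mu(x))\leq2\sigma_p(A)K(\tau,f)$. As $\norm{f}_E\leq2\norm{x}_{E,\max}$, the result follows by $K$-monotonicity.
\end{proof}

\begin{corollary}\label{5Final}
Let $2<p<\infty$ and let $A$ be the set given by Corollary \ref{4Exact}. For any $E\in{\rm Int}(\ell^1,\ell^p)$, there is a constant $C$ such that
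$$
C^{-1}\norm{x}_{E,\inf}\,\leq\,\norm{x}_E\,\leq\,C\,\norm{x}_{E,\max},\qquad x\in M_A.
$$
For $1\leq q<\infty$, the sequence $(E_{ij})_{(i,j)\in A}$ is unconditional in $S^q$ if and only if $q\leq p$.
\end{corollary}

\begin{proof}
The first assertion is Proposition \ref{5Symmetric} applied to the sets $A\cap[n]^2$. Taking $E=\ell^q$, we see that $A$ is a $\sigma(q)$-set for $1\leq q\leq p$. By Corollary \ref{4Exact} (2), it is not one for $q>p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGMM} N. Alon, I. Balla, L. Gishboliner, A. Mond and F. Mousset, {\it The minrank of random graphs over arbitrary fields}, Israel J. Math. 235 (2020), 63--77.

\bibitem{AHK} S. Arora, E. Hazan and S. Kale, {\it The multiplicative weights update method: a meta-algorithm and applications}, Theory Comput. 8 (2012), 121--164.

\bibitem{B} J. Bourgain, {\it Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. 162 (1989), 227--245.

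\bibitem{CW} M. Caspers and G. Wildschut, {\it On the complete bounds of $L_p$-Schur multipliers}, Arch. Math. (Basel) 113 (2019), 189--200.

\bibitem{H} A. Harcharras, {\it Fourier analysis, Schur multipliers on $S^p$ and non-commutative $\Lambda(p)$-sets}, Studia Math. 137 (1999), 203--260.

\bibitem{HNO} A. Harcharras, S. Neuwirth and K. Oleszkiewicz, {\it Lacunary matrices}, Indiana Univ. Math. J. 50 (2001), 1675--1689.

\bibitem{HRo} M. Hardt and G. N. Rothblum, {\it A multiplicative weights mechanism for privacy-preserving data analysis}, Proc. 51st IEEE Symposium on Foundations of Computer Science (2010), 61--70.

\bibitem{HRe} I. Haviv and O. Regev, {\it The restricted isometry property of subsampled Fourier matrices}, Geometric aspects of functional analysis, Lecture Notes in Math. 2169, Springer, 2017, 163--179.

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, {\it On a problem of K. Zarankiewicz}, Colloq. Math. 3 (1954), 50--57.

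\bibitem{LMS} C. Le Merdy and F. Sukochev, {\it Rademacher averages on noncommutative symmetric spaces}, J. Funct. Anal. 255 (2008), 3329--3355.

\bibitem{LP} F. Lust-Piquard, {\it In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. 303 (1986), 289--292.

\bibitem{LPP} F. Lust-Piquard and G. Pisier, {\it Non commutative Khintchine and Paley inequalities}, Ark. Mat. 29 (1991), 241--260.

\bibitem{P1} G. Pisier, {\it Remarks on the non-commutative Khintchine inequalities for $0<p<2$}, J. Funct. Anal. 256 (2009), 4128--4161.

\bibitem{P2} G. Pisier, {\it Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. 49 (2012), 237--323.

\bibitem{R} W. Rudin, {\it Trigonometric series with gaps}, J. Math. Mech. 9 (1960), 203--227.

\bibitem{S} G. Sparr, {\it Interpolation of weighted $L_p$-spaces}, Studia Math. 62 (1978), 229--271.

\bibitem{T} M. Talagrand, {\it Sections of smooth convex bodies via majorizing measures}, Acta Math. 175 (1995), 273--300.

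\end{thebibliography}

\end{document}
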